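\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\ZZ}{\mathbb{Z}}
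\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Lg}{\mathcal{L}\mathfrak{g}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\vc}{\vec{c}}
\newcommand{\vx}{\vec{x}}
\newcommand{\vw}{\vec{\omega}}

\numberwithin{equation}{section}

\title{Kac's conjecture for weighted projective lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kac's constant term conjecture for all weighted projective lines, by expressing the root multiplicities of the loop algebra of any symmetric Kac--Moody algebra through Kac polynomials. In wild type we also identify the positive rank part of this loop algebra with the Hall Lie algebra generated by the line bundles.
\end{abstract}

\maketitle

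\section{Introduction}

By a theorem of Happel \cite{Hap}, there are two kinds of connected hereditary categories with a tilting object over an algebraically closed field, up to derived equivalence: representations of a quiver $Q$, and coherent sheaves on a weighted projective line $\XX$. In both cases the rigid objects are governed by combinatorial data. For instance, Bertani-{\O}kland, Oppermann and Wr{\aa}lsen \cite{BOW} recover a tilting sheaf from a graded quiver and a list of ranks, by reducing to representations of a quiver. One would like to have similar control over all indecomposable objects.

For quivers without loops this is provided by Kac's theory \cite{K1}. The dimension vectors of the indecomposables are the positive roots of a Kac--Moody algebra $\fg$, and the absolutely indecomposable representations of dimension vector $\alpha$ over $\FF_q$ are counted by a polynomial $A_\alpha(q)$. Kac conjectured that $A_\alpha(0)=\dim\fg_\alpha$ and that $A_\alpha$ has nonnegative coefficients. After the indivisible case was settled in \cite{CV}, the first conjecture was proved in \cite{Hau} and the second in \cite{HLR}.

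For a weighted projective line the role of $\fg$ is taken by the loop algebra $\Lg$ attached to a star-shaped quiver. This is an extension of $\fg[z^{\pm1}]$, given by generators and relations. Schiffmann related its quantization to the Hall algebra of $\coh\XX$ (\cite{S1}), and Crawley-Boevey showed that the classes of the indecomposable sheaves are its positive roots (\cite{CB}). The absolutely indecomposable sheaves of class $\beta$ are again counted by a polynomial $A^\XX_\beta(q)$ (see \cite{S2,Me}). Schiffmann's analogue of Kac's conjecture \cite[Section~8]{S2} predicts that
\[ A^\XX_\beta(0)=\dim(\Lg)_\beta. \]
In the domestic and tubular cases $\Lg$ is an affine or a toroidal Lie algebra, and both sides can be read off from a classification. In the wild case the kernel of $\Lg\to\fg[z^{\pm1}]$ is large, and to our knowledge the right hand side had not been determined.

The main result of this paper is that the conjecture holds for every weight sequence (Theorem~\ref{thm.kac}). The essential step concerns an arbitrary quiver without loops. We show that
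\[ \dim(\Lg)_{\alpha+n\delta}=A_\alpha(1) \]
for all $\alpha>0$ and $n\in\ZZ$, and that the whole polynomial $A_\alpha(q)$ is the numerator of a Hilbert series of a subalgebra of $\Lg$ (Theorem~\ref{thm.mult}). As a by-product we obtain a proof of both of Kac's original conjectures which uses no quiver varieties.

Schiffmann formulates his conjecture by means of a Lie algebra of constructible functions. We prove that in wild type the Lie algebra of constructible functions generated by the line bundles is the entire positive rank part of $\Lg$, and not a proper quotient (Theorem~\ref{thm.hall}). So the conjecture holds in this form as well.

Our method is to read Hua's formula for Kac polynomials \cite{Hua} as the character of an enveloping vertex algebra. The filtration used for this goes back to Feigin and Stoyanovsky \cite{FS}, and the use of tensor powers of a lattice vertex algebra to Georgiev \cite{Ge}, both in finite type. The similarity between Hua's formula and their fermionic characters was exploited in \cite{Mo}. Dotsenko and Mozgovoy \cite{DM} used enveloping vertex algebras to prove positivity of Donaldson--Thomas invariants of symmetric quivers. A description of quantum loop algebras at a generic parameter by rational functions is given in \cite{N}. The passage from quivers to sheaves rests on Mellit's count of parabolic bundles \cite{Me}.

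Here is an outline of the paper.

Section~\ref{sec.background} fixes notation and states the results we use on Kac polynomials, weighted projective lines, loop algebras and vertex algebras.

In Section~\ref{sec.relations} we derive relations between the positive generators of $\Lg$.

In Section~\ref{sec.mult} we show that these relations are complete, and compute the root multiplicities.

Section~\ref{sec.count} contains the proof of Kac's conjecture for $\coh\XX$.

In Section~\ref{sec.hall} we recover the positive rank part of $\Lg$ from the line bundles.

We end in Section~\ref{sec.questions} with a list of what is settled and what remains open.

\section{Background}\label{sec.background}

All Lie algebras are complex.

\subsection{Kac polynomials}

Let $Q$ be a finite quiver without loops, with totally ordered vertex set $I$. Let $m_{ij}$ be the number of arrows joining $i$ and $j$, in either direction, so that $m_{ii}=0$. The \emph{root lattice} $R=\bigoplus_i\ZZ\alpha_i$ carries the form $(\alpha_i,\alpha_j)=2\delta_{ij}-m_{ij}$. We write $R_+$ for the set of nonzero elements with nonnegative coefficients, and $\fg$ for the derived Kac--Moody algebra with this Cartan matrix. By \cite{K1}, the polynomial $A_\alpha(q)$ is nonzero precisely when $\alpha\in R_+$ is a root of $\fg$.

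A \emph{multipartition} $\mu$ consists of a partition $(\mu_{i1}\ge\mu_{i2}\ge\cdots)$ for each $i\in I$. If $n_{ik}$ is the number of parts of the $i$-th partition which are equal to $k$, we put
\begin{gather*}
 |\mu|=\sum_{i,a}\mu_{ia}\alpha_i,\qquad
 b_\mu(x)=\prod_{i,k}\prod_{l=1}^{n_{ik}}(1-x^l),\\
 N(\mu)=\frac12\sum_{(i,a),(j,b)}(\alpha_i,\alpha_j)\min(\mu_{ia},\mu_{jb}).
\end{gather*}
We denote by $\Exp$ the plethystic exponential. It is injective, and it sends the Hilbert series of a graded vector space to that of its symmetric algebra.

\begin{theorem}[\cite{Hua}]\label{thm.hua}
We have
\[ \sum_\mu\frac{x^{N(\mu)}}{b_\mu(x)}X^{|\mu|}
 =\Exp\Big(\sum_{\alpha\in R_+}\frac{x\,A_\alpha(x^{-1})}{1-x}X^\alpha\Big). \]
\end{theorem}

\subsection{Weighted projective lines}

We refer to \cite{GL,CB} for the following. Let $\XX$ be the weighted projective line with weights $p_1,\dots,p_t\ge2$ at distinct rational points $\lambda_1,\dots,\lambda_t$. Its Picard group is generated by $\vx_1,\dots,\vx_t,\vc$, subject to $p_i\vx_i=\vc$. Each line bundle has a unique expression
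\[ L=\cO\Big(l\vc+\sum_i a_i\vx_i\Big),\qquad 0\le a_i<p_i. \]
We call $a_i=a_i(L)$ its $i$-th \emph{residue}, and put $\deg L=l+\sum a_i/p_i$. There are no nonzero maps from a line bundle to one of smaller degree. Serre duality says that $\Ext^1(E,F)$ is dual to $\Hom(F,E(\vw))$, where $\vw=(t-2)\vc-\sum\vx_i$. We put
\[ \kappa=\deg\cO(\vw)=\sum_i(1-1/p_i)-2, \]
and call $\XX$ \emph{wild} if $\kappa>0$.

The \emph{star} of $\XX$ is the quiver with a central vertex $*$ and arms
\[ *\leftarrow i1\leftarrow i2\leftarrow\cdots\leftarrow i(p_i-1),\qquad 1\le i\le t. \]
Its Cartan matrix has determinant $-\kappa\prod p_i$. If $R$ is its root lattice, then $K_0(\coh\XX)=R\oplus\ZZ\delta$, where the line bundle above has class $\alpha_*+\sum_i\sum_{j\le a_i}\alpha_{ij}+l\delta$. The coefficient of $\alpha_*$ in a class $\beta$ is its rank $\rk\beta$.

Vector bundles on $\XX$ are the same as parabolic bundles on $\PP^1$. A bundle of class $r\alpha_*+\sum r_{ij}\alpha_{ij}+n\delta$ is given by a bundle of rank $r$ and degree $n$ on $\PP^1$, its \emph{underlying bundle}, together with a flag of subspaces of dimensions $r_{i1}\ge r_{i2}\ge\cdots$ in the fibre at each $\lambda_i$. Taking the underlying bundle is an exact functor, and it sends the line bundle $L$ above to $\cO_{\PP^1}(l)$.

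\subsection{Loop algebras}

Let $Q$ be any quiver without loops. The \emph{loop algebra} $\Lg$ (see \cite{MRY,CB}) has generators $e_{i,r},f_{i,r},h_{i,r}$ for $i\in I$ and $r\in\ZZ$, and a central generator $c$. The relations are
\begin{gather*}
 [h_{i,r},h_{j,s}]=r(\alpha_i,\alpha_j)\delta_{r,-s}c,\qquad
 [e_{i,r},f_{j,s}]=\delta_{ij}(h_{i,r+s}+r\delta_{r,-s}c),\\
 [h_{i,r},e_{j,s}]=(\alpha_i,\alpha_j)e_{j,r+s},\qquad
 [h_{i,r},f_{j,s}]=-(\alpha_i,\alpha_j)f_{j,r+s},\\
 [e_{i,r},e_{i,s}]=0=[f_{i,r},f_{i,s}],\\
 (\ad e_{i,0})^{m_{ij}+1}e_{j,s}=0=(\ad f_{i,0})^{m_{ij}+1}f_{j,s}\quad(i\ne j).
\end{gather*}
It is graded by $R\oplus\ZZ\delta$, with $e_{i,r}$, $f_{i,r}$, $h_{i,r}$ in degrees $\alpha_i+r\delta$, $-\alpha_i+r\delta$, $r\delta$. It maps onto $\fg[z^{\pm1}]$, and it has an involution exchanging $e_{i,r}$ and $f_{i,r}$.

Let $\fn$ be the subalgebra generated by all $e_{i,r}$, and $\fn^{\ge0}$ the one generated by the $e_{i,r}$ with $r\ge0$. The relations show that $\Lg$ is spanned by $\fn$, its image under the involution, the $h_{i,r}$ and $c$. In particular the $R$-degrees occurring in $\Lg$ lie in $R_+\cup\{0\}\cup-R_+$, and $\dim(\Lg)_{n\delta}=|I|$ for $n\neq0$.

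\subsection{Conformal algebras and vertex algebras}

We use the following standard facts, for which we refer to \cite{B,K2,P}.

A \emph{distribution} with values in a Lie algebra is a series $a(z)=\sum_{n\in\ZZ}a_{[n]}z^{-n-1}$. Two distributions are \emph{local} if $[a(z),b(w)]$ is killed by a power of $z-w$. For $k\ge0$ one puts
\[ (a_{(k)}b)(w)=\Res_z(z-w)^k[a(z),b(w)], \]
so that
\begin{equation}\label{eq.product}
 (a_{(k)}b)_{[n]}=\sum_{j=0}^k(-1)^j\binom kj[a_{[k-j]},b_{[n+j]}].
\end{equation}
By Dong's lemma, pairwise local distributions generate a \emph{Lie conformal algebra} under these products and the derivative $\partial$. It is spanned by the derivatives of the right-normed products of the generators, and its coefficients span a Lie subalgebra.

Conversely, a Lie conformal algebra $C$ has a Lie algebra of coefficients $\Lie C$. It is spanned by symbols $a_{[n]}$, linear in $a\in C$, subject to $(\partial a)_{[n]}=-na_{[n-1]}$. The bracket is
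\begin{equation}\label{eq.bracket}
 [a_{[l]},b_{[n]}]=\sum_{j\ge0}\binom lj(a_{(j)}b)_{[l+n-j]}.
\end{equation}
The $a_{[n]}$ with $n\ge0$ span a subalgebra $\Lie^{\ge0}C$. The induced module
\[ U(C)=U(\Lie C)\otimes_{U(\Lie^{\ge0}C)}\CC\vac \]
is the \emph{enveloping vertex algebra} of $C$. It contains $C$ via $a\mapsto a_{[-1]}\vac$. If $C$ is graded, then $U(C)\cong\Sym C$ as graded vector spaces, by the Poincar\'e--Birkhoff--Witt theorem.

\subsubsection{The lattice vertex algebra}\label{sec.lattice}

Choose a nondegenerate even lattice $R'\supseteq R$, taking $R'=R$ if $R$ is nondegenerate, and let $\fh=\CC\otimes R'$. The lattice vertex algebra is $V=\bigoplus_{\gamma\in R'}V_\gamma$. Here $V_\gamma$ is the free module on a vector $e^\gamma$ over the polynomial ring in the operators $h(-k)$, for $h$ in a basis of $\fh$ and $k>0$. It is graded by \emph{weight}: we have $\wt e^\gamma=(\gamma,\gamma)/2$, and $h(-k)$ raises the weight by $k$. Then
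\begin{equation}\label{eq.weight}
 \wt\partial a=\wt a+1,\qquad \wt(a_{(k)}b)=\wt a+\wt b-k-1.
\end{equation}
We need the following properties.
\begin{itemize}
\item[(V1)] The operator $h(0)$ acts on $V_\gamma$ by $(h,\gamma)$. The $h(k)$ with $k>0$ commute and lower the weight, and their common kernel in $V_\gamma$ is $\CC e^\gamma$. We have $[h(k),\partial]=kh(k-1)$ and $[h(k),e^\gamma_{(n)}]=(h,\gamma)e^\gamma_{(n+k)}$.
\item[(V2)] The product $e^\gamma_{(n)}e^{\gamma'}$ vanishes for $n\ge-(\gamma,\gamma')$, and it equals $\pm e^{\gamma+\gamma'}$ for $n=-(\gamma,\gamma')-1$.
\item[(V3)] The series $e^{\gamma_1}(z_1)\cdots e^{\gamma_n}(z_n)\vac$ is the expansion of
\[ \pm\prod_{a<b}(z_a-z_b)^{(\gamma_a,\gamma_b)}\,
 \exp\Big(\sum_{k>0}\sum_a\frac{\gamma_a(-k)z_a^k}{k}\Big)e^{\gamma_1+\dots+\gamma_n}. \]
\end{itemize}
As in \cite{MRY}, there is a homomorphism $\Lg\to\Lie V$ with
\[ e_{i,r}\mapsto e^{\alpha_i}_{[r]},\qquad f_{i,r}\mapsto\pm e^{-\alpha_i}_{[r]},\qquad
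 h_{i,r}\mapsto(\alpha_i(-1)\vac)_{[r]},\qquad c\mapsto\vac_{[-1]}. \]
(The Serre relations hold because $V_{\pm(\alpha_j+(m_{ij}+1)\alpha_i)}$ has no nonzero vectors of weight one.)

\section{Relations in the loop algebra}\label{sec.relations}

In this section we find relations between the elements $e_{i,r}$ which do not involve the other generators of $\Lg$.

\begin{definition}
A family of elements $e_{i,r}$ of a Lie algebra is \emph{admissible} if the distributions $e_i(z)=\sum_re_{i,r}z^{-r-1}$ satisfy the following.
\begin{itemize}
\item[(R1)] $(z-w)^{m_{ij}}[e_i(z),e_j(w)]=0$ for all $i,j$.
\item[(R2)] For $i\ne j$, $p\ge1$ and $N>m_{ij}$ we have
\[ \sum_{\substack{n_1,\dots,n_p\ge0\\ n_1+\dots+n_p=N-p}}e_{i(n_1)}\cdots e_{i(n_p)}e_j=0. \]
\end{itemize}
\end{definition}

\begin{lemma}\label{lem.simple}
Assume that $m_{ij}\le1$ for all $i,j$. Then a family is admissible if it satisfies \textup{(R1)} and $[e_{i,0},[e_{i,0},e_{j,s}]]=0$ for all $i,j,s$.
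\end{lemma}

\begin{proof}
By (R1) the operators $e_{i(n)}$ commute for fixed $i$, and they kill $e_j$ for $n\ge m_{ij}$. So the only terms of (R2) to consider are $e_{i(0)}^Ne_j$ with $N\ge2$. These vanish by assumption.
\end{proof}

The relations (R2) are those of a local Weyl module for $\mathfrak{sl}_2$ (compare \cite{CP}). We give the short argument.

\begin{proposition}\label{prop.admissible}
The generators $e_{i,r}$ of $\Lg$ form an admissible family.
\end{proposition}

\begin{proof}
For $i=j$, (R1) is a defining relation. Let $i\ne j$ and $m=m_{ij}$. The derivations $\ad e_{i,0}$ and $\ad f_{i,0}$ are nilpotent on each generator, hence locally nilpotent. So the set of $R$-degrees of $\Lg$ is stable under the reflection in $\alpha_i$. This reflection sends $\alpha_j+(m+1)\alpha_i$ to $\alpha_j-\alpha_i$. Therefore $\Lg$ vanishes in $R$-degree $\alpha_j+(m+1)\alpha_i$.

Fix $k\in\ZZ$. For $n\ge0$ let $E_n$, $F_n$ and $H_n$ be the operators on $\Lg[[w^{\pm1}]]$ obtained by applying $\Res_z(z-w)^n\ad(-)$ to $z^ke_i(z)$, $z^{-k}f_i(z)$ and $h_i(z)$. Since $\ad c=0$, they satisfy
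\[ [E_n,E_l]=0,\qquad [E_n,F_l]=H_{n+l},\qquad [H_n,E_l]=2E_{n+l}. \]
The vector $v=e_j(w)$ is killed by all $F_n$, by $H_n$ for $n>0$, and by $E_0^{m+1}$.

Put $E=\sum_{n\ge0}E_nu^{n+1}$ and $H=\sum_{n\ge1}H_nu^n$. Then $[F_1,E]=-H$ and $[H,E]=2(u\partial_u-1)E$. It follows that for $p\ge2$
\[ F_1E^pv=-p(p-1)\big((u\partial_u-1)E\big)E^{p-2}v=-p\,(u\partial_u-p+1)E^{p-1}v. \]
Writing $v_{p,N}$ for the coefficient of $u^N$ in $E^pv$, this says
\[ F_1v_{p,N}=-p(N-p+1)v_{p-1,N}. \]
If $N>m$, then $v_{N,N}=E_0^Nv=0$. By descending induction $v_{p,N}=0$ for all $p\ge1$. For $k=0$ this is (R2). The equation $v_{1,m+1}=0$, for all $k$, is (R1).
\end{proof}

\section{Root multiplicities}\label{sec.mult}

Throughout this section $Q$ is an arbitrary quiver without loops. Our aim is the following result.

\begin{theorem}\label{thm.mult}
Let $\alpha\in R_+$.
\begin{enumerate}
\item For all $n\in\ZZ$ we have $\dim(\Lg)_{\alpha+n\delta}=A_\alpha(1)$.
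\item We have
\[ \sum_{n\ge0}\dim\fn^{\ge0}_{\alpha+n\delta}\;q^n=\frac{A_\alpha(q)}{1-q}. \]
\item The relations \textup{(R1)} and \textup{(R2)} are defining relations for $\fn$, and the map $\fn\to\Lie V$ is injective.
\end{enumerate}
\end{theorem}

Let $\tilde\fn$ be the Lie algebra defined by (R1) and (R2), and let $C$ be the Lie conformal algebra generated by the distributions $e_i(z)$ with values in $\tilde\fn$. It is graded by $R_+$ and by weight, where $a$ has weight $w$ if each $a_{[n]}$ has $\delta$-degree $n+1-w$. Thus $\wt e_i=1$, and \eqref{eq.weight} holds. By Proposition~\ref{prop.admissible} we have homomorphisms
\begin{equation}\label{eq.chain}
 \Lie C\twoheadrightarrow\tilde\fn\twoheadrightarrow\fn\to\Lie V.
\end{equation}
Their composition is induced by a homomorphism of graded Lie conformal algebras $C\to V$, $e_i\mapsto e^{\alpha_i}$.

We will describe the dual of $U(C)$ by rational functions. In Subsection~\ref{sec.upper} the relations give an upper bound for this space of functions. In Subsection~\ref{sec.lower} we see that the bound is attained by functions coming from tensor powers of $V$. The theorem is deduced in Subsection~\ref{sec.proof}.

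\subsection{The upper bound}\label{sec.upper}

Fix $\alpha=\sum n_i\alpha_i\in R_+$, and a set $Z$ of variables $z_{ia}$ with $1\le a\le n_i$. We call $i$ the \emph{colour} of $z_{ia}$. Products of fields are taken in the order of the colours. Let $\xi$ be a linear form on the part of $U(C)_\alpha$ of weight $w$, extended by zero, and put
\[ G^\xi=\xi\Big(\prod_{i,a}e_i(z_{ia})\,\vac\Big),\qquad
 D=\prod_{i<j}\prod_{a,b}(z_{ia}-z_{jb})^{m_{ij}}. \]
This series determines $\xi$, since the $e_{i,r}$ generate $\Lie C$ by \eqref{eq.product}. It is homogeneous of degree $w-\sum n_i$, and symmetric in the variables of each colour.

By (R1), the fields may be permuted freely after multiplication by $D$. Moving any one of them next to $\vac$, we see that $DG^\xi$ contains no negative powers of its variable. Hence $DG^\xi$ is a polynomial. The series $G^\xi$ lies in a ring of iterated Laurent series, with one group of variables for each colour. This ring is a domain, so we may identify $G^\xi$ with a rational function with denominator $D$. Let $\cG$ be the span of these functions for all $w$. It is the graded dual of $U(C)_\alpha$, and its homogeneous parts are finite dimensional.

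Let $\mu$ be a multipartition with $|\mu|=\alpha$. Divide the variables of colour $i$ into \emph{clusters} of sizes $\mu_{i1},\mu_{i2},\dots$, and set all variables of the $a$-th cluster equal to $y_{ia}$. This turns $G\in\cG$ into a rational function $G_\mu$ of the $y_{ia}$. The same substitution can be made in the series, since fields of the same colour commute. We put
\[ \Delta_\mu=\prod_{(i,a)<(j,b)}(y_{ia}-y_{jb})^{(\alpha_i,\alpha_j)\min(\mu_{ia},\mu_{jb})}, \]
and denote by $S_\mu$ the ring of those polynomials in the $y_{ia}$ which are invariant under permuting clusters of the same colour and size.

Choose a total order on the multipartitions of $\alpha$ which refines the componentwise dominance order.

\begin{proposition}\label{prop.upper}
Let $G\in\cG$ be such that $G_\nu=0$ for all $\nu>\mu$. Then $G_\mu\in\Delta_\mu S_\mu$.
\end{proposition}

\begin{proof}
We first bound the poles of $G_\mu$. Let $i\ne j$ and $m=m_{ij}$. The field $e_i(z)^k$ on $U(C)$ belongs to the vector $e_{i,-1}^k\vac$. Split $e_i(z)$ into its regular and its singular part. These commute, so the binomial formula and (R2) show that $e_i(z)^k$, applied to the vector $e_j$, has a pole of order at most $m$. By \eqref{eq.bracket} this means that
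\[ (z-w)^m[e_i(z)^k,e_j(w)]=0. \]
Using this $l$ times we find $(z-w)^{ml}[e_i(z)^k,e_j(w)^l]=0$. By symmetry the exponent $ml$ may be replaced by $m\min(k,l)$. Now $G_\mu$ is obtained by applying a linear form to $\prod e_i(y_{ia})^{\mu_{ia}}\vac$. Permuting these fields as above, we see that
\[ G_\mu\cdot\prod_{i<j}\prod_{a,b}(y_{ia}-y_{jb})^{m_{ij}\min(\mu_{ia},\mu_{jb})} \]
is a polynomial.

Next we consider the zeros. Take two clusters of the same colour, of sizes $k\ge l$, with variables $y$ and $y+u$. Specialize all other clusters in the polynomial $DG$. Of the remaining $k+l$ variables, set $s$ equal to $y+u$ and the others equal to $y$, and call the result $g_s$. Since $DG$ is symmetric in these variables, it is a polynomial in the power sums $\sum(z-y)^r=su^r$, $r\geq1$. Therefore the coefficient of $u^N$ in $g_s$ is a polynomial in $s$ of degree at most $N$.

For the $2l$ values $s=0,\dots,l-1$ and $s=k+1,\dots,k+l$, the cluster sizes form a multipartition which strictly dominates $\mu$, so $g_s=0$. Hence the coefficients with $N<2l$ vanish identically, and $u^{2l}$ divides $g_l$. As $D$ does not vanish along $u=0$, the function $G_\mu$ has a zero of order at least $2l$ there.

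Thus $G_\mu/\Delta_\mu$ is a polynomial. It lies in $S_\mu$, since both $G_\mu$ and $\Delta_\mu$ have the required invariance.
\end{proof}

\subsection{The lower bound}\label{sec.lower}

Let $\bar C$ be the image of $C$ in $V$. The Lie algebra $\Lie\bar C$ acts on $V^{\otimes k}$, and $\Lie^{\ge0}\bar C$ kills $\vac^{\otimes k}$. So we have maps of $\Lie C$-modules
\[ U(C)\twoheadrightarrow U(\bar C)\to V^{\otimes k}. \]
Let $\cG'\subseteq\cG$ be the span of the functions which come from homogeneous linear forms on the $V^{\otimes k}$, $k\ge1$.

\begin{proposition}\label{prop.lower}
Every element of $\Delta_\mu S_\mu$ is of the form $G_\mu$, for some $G\in\cG'$ with $G_\nu=0$ for all $\nu>\mu$.
\end{proposition}

\begin{proof}
For a set $Y$ of coloured variables let $\Delta(Y)$ be the product of the factors $(y-y')^{(\alpha_i,\alpha_j)}$, taken over all pairs $\{y,y'\}\subseteq Y$, where $y$ and $y'$ have colours $i\le j$. It vanishes when two variables of the same colour coincide. The $\alpha_i$ are linearly independent. So by (V3), the functions obtained from linear forms on $V$ are the products $f(Y)\Delta(Y)$, where $f$ is any polynomial in the power sums of the variables of each colour.

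Let $k$ be the largest part of $\mu$, and let $\mu'_{is}$ be the number of $a$ with $\mu_{ia}\ge s$. Taking a tensor product of $k$ linear forms, we see that $\cG'$ contains
\[ G=\sum_{Z=Z_1\sqcup\dots\sqcup Z_k}\ \prod_{s=1}^kf_s(Z_s)\Delta(Z_s). \]
Here the sum is over the decompositions in which $Z_s$ has $\mu'_{is}$ variables of colour $i$, and the $f_s$ are arbitrary polynomials which are symmetric in each colour.

A summand contributes to $G_\nu$ only if each $Z_s$ meets each cluster of $\nu$ at most once. In that case, for all $i$ and $a$,
\[ \nu_{i1}+\dots+\nu_{ia}\le\sum_s\min(a,\mu'_{is})=\mu_{i1}+\dots+\mu_{ia}. \]
Hence $G_\nu=0$ for $\nu>\mu$. For $\nu=\mu$ all these inequalities are equalities, which forces $Z_s$ to meet exactly the clusters of size at least $s$. Let $Y_s=\{y_{ia}\mid\mu_{ia}\ge s\}$. Then $G_\mu$ is a positive integer multiple of
\[ \prod_sf_s(Y_s)\Delta(Y_s)=\Delta_\mu\prod_sf_s(Y_s). \]
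The products $\prod_sf_s(Y_s)$ span a subring of $S_\mu$. It contains the power sums of the variables of each colour in $Y_s\setminus Y_{s+1}$, so it is all of $S_\mu$.
\end{proof}

\subsection{Comparison with Hua's formula}\label{sec.proof}

We can now determine $C$.

\begin{proposition}\label{prop.conformal}
The map $C\to V$ is injective, and its image is stable under the operators $h(k)$ with $h\in\fh$ and $k\ge0$. For $\alpha\in R_+$, the $\CC[\partial]$-module $C_\alpha$ is a free direct summand of $V_\alpha$. It has a finite homogeneous basis $B_\alpha$, and
\[ \sum_{b\in B_\alpha}q^{1-\wt b}=A_\alpha(q). \]
\end{proposition}

\begin{proof}
Filter $\cG$ by the subspaces $\{G\mid G_\nu=0\text{ for all }\nu>\mu\}$. For the smallest multipartition all clusters have size one, so that $G_\mu=G$. By Propositions~\ref{prop.upper} and~\ref{prop.lower}, the factors of this filtration are therefore the spaces $\Delta_\mu S_\mu$, and $\cG'=\cG$. The latter equality shows that $U(C)\to U(\bar C)$ is injective. Hence $C=\bar C$.

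The function $\Delta_\mu$ has degree $N(\mu)-\sum n_i$, so it corresponds to weight $N(\mu)$. The Hilbert series of $S_\mu$ is $1/b_\mu(x)$. Thus, if $x$ records the weight, the Hilbert series of $U(C)\cong\Sym C$ is the left hand side of Theorem~\ref{thm.hua}. It follows that $C_\alpha$ has Hilbert series $xA_\alpha(x^{-1})/(1-x)$.

The space $C$ is spanned by the derivatives of the right-normed products of the $e^{\alpha_i}$. By (V1) it is stable under the $h(k)$ with $k\ge0$. Choose $h$ with $(h,\alpha)=1$. On $V_\alpha$ the operator $h(1)$ is locally nilpotent, and $[h(1),\partial]=1$. Any module with these two properties is the free $\CC[\partial]$-module on the kernel of $h(1)$. This applies to both $C_\alpha$ and $V_\alpha$. Taking for $B_\alpha$ a homogeneous basis of $C_\alpha\cap\ker h(1)$, we obtain the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.mult}]
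By Proposition~\ref{prop.conformal} the map $\Lie C\to\Lie V$ is injective. So the two surjections in \eqref{eq.chain} are isomorphisms, which proves (3). Moreover
\begin{equation}\label{eq.basis}
 \{\,b_{[n-1+\wt b]}\mid b\in B_\alpha\,\}\quad\text{is a basis of}\quad\fn_{\alpha+n\delta}=(\Lg)_{\alpha+n\delta}.
\end{equation}
This gives (1). By \eqref{eq.product} we have $\fn^{\ge0}=\Lie^{\ge0}C$. So $\fn^{\ge0}_{\alpha+n\delta}$ is spanned by those elements of \eqref{eq.basis} for which $1-\wt b\le n$. This gives (2).
\end{proof}

\begin{remark}
We have not used the results of \cite{CV,Hau,HLR}, and both of Kac's conjectures for $Q$ follow. The coefficients of $A_\alpha$ are nonnegative by Proposition~\ref{prop.conformal}. By Theorem~\ref{thm.mult}(2), $A_\alpha(0)$ is the multiplicity of $\alpha$ in the subalgebra generated by the $e_{i,0}$. This subalgebra satisfies the Serre relations and maps onto the positive part of $\fg$. By \cite{GK} the two are isomorphic.
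\end{remark}

\section{Counting indecomposable sheaves}\label{sec.count}

From now on $Q$ is the star of a weighted projective line $\XX$. In this section $\XX$ is defined over $\FF_q$, and we prove the main result.

\begin{theorem}\label{thm.kac}
Let $\beta$ be the class of a nonzero coherent sheaf on $\XX$. Then
\[ A^\XX_\beta(0)=\dim(\Lg)_\beta. \]
If $\beta=\alpha+n\delta$ with $\alpha\in R_+$ of positive rank, then both sides are equal to $A_\alpha(1)$.
\end{theorem}

Let $\alpha=r\alpha_*+\sum r_{ij}\alpha_{ij}$ with $r>0$ and $r\ge r_{i1}\ge\dots\ge r_{i,p_i-1}\ge0$. For $d\ge0$, let $F_{\alpha,d}(q)$ be the number of absolutely indecomposable bundles of class $\alpha-d\delta$ whose underlying bundle has no summand of positive degree. Put $F_\alpha(q,y)=\sum_dF_{\alpha,d}(q)y^d$. We identify $X^\alpha$ with the monomial $T^r\prod_{i}\prod_{j=1}^{p_i}x_{ij}^{r_{i,j-1}-r_{ij}}$, where $r_{i0}=r$ and $r_{ip_i}=0$.

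\begin{theorem}[\cite{Me}]\label{thm.mellit}
The numbers $F_{\alpha,d}(q)$ are the values of the rational functions determined by
\[ \Exp\Big(\sum_\alpha\frac{F_\alpha(q,y)}{q-1}X^\alpha\Big)
 =\sum_\nu\frac{T^{|\nu|}\prod_{i=1}^t\tilde H_\nu(x_{i1},\dots,x_{ip_i};q,y)}
 {\prod(q^{a}-y^{l+1})(q^{a+1}-y^{l})}. \]
Here $\nu$ runs over all partitions, $\tilde H_\nu$ is the modified Macdonald polynomial, and the product in the denominator is over the boxes of $\nu$, with arm length $a$ and leg length $l$.
\end{theorem}

Transposing $\nu$ has the effect of exchanging $q$ and $y$, both in $\tilde H_\nu$ and in the denominator. We only use the resulting fact that
\[ H_\alpha(q,y)=(1-y)F_\alpha(q,y) \]
is a rational function which is \emph{symmetric} in $q$ and $y$. The next statement is a formal consequence of it.

\begin{proposition}\label{prop.constant}
For $\alpha$ as above and any $n\in\ZZ$ we have $A^\XX_{\alpha+n\delta}(0)=A_\alpha(1)$.
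\end{proposition}

\begin{proof}
Suppose that the underlying bundle of a parabolic bundle is $E'\oplus E''$, where the degrees of the line bundle summands of $E'$ exceed those of $E''$ by at least $t$. Then $\Hom(E'',E')\to\bigoplus_i\Hom(E''_{\lambda_i},E'_{\lambda_i})$ is surjective. Replacing $E''$ by the graph of a suitable morphism, we make the decomposition compatible with all flags. So for an indecomposable parabolic bundle of rank $r$, the degrees of the summands of the underlying bundle differ by at most $rt$. Since twisting by $\vc$ adds $r\delta$ to the class, we get
\[ F_{\alpha,d}(q)=A^\XX_{\alpha+n\delta}(q)\qquad\text{for } d\ge r^2t\text{ with }d\equiv-n\pmod r. \]

In particular $(1-y^r)F_\alpha\in\QQ(q)[y]$. Hence the reduced denominator of $H_\alpha$ has the form $u(q)v(y)$ with $v(0)\ne0$. By symmetry also $u(0)\ne0$. So $H_\alpha$ is a symmetric power series in $q$ and $y$.

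The bundles counted by $F_{\alpha,0}$ have trivial underlying bundle. They are thus the absolutely indecomposable representations of $Q$ of dimension vector $\alpha$ in which all maps are injective. Since $r>0$, injectivity is automatic for an indecomposable representation. Therefore $H_\alpha(q,0)=A_\alpha(q)$, and by symmetry
\[ \sum_dF_{\alpha,d}(0)y^d=\frac{H_\alpha(0,y)}{1-y}=\frac{A_\alpha(y)}{1-y}. \]
For large $d$ the coefficient of $y^d$ on the right is $A_\alpha(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.kac}]
Write $\beta=\alpha+n\delta$, and assume first that $\rk\alpha>0$. Then the indecomposable sheaves of class $\beta$ are vector bundles. If the coefficients of $\alpha$ are nonnegative and weakly decreasing along the arms, we combine Proposition~\ref{prop.constant} with Theorem~\ref{thm.mult}(1). Otherwise there are no bundles of class $\beta$, and no indecomposable representations of dimension vector $\alpha$, so both sides vanish.

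Now let $\rk\alpha=0$. If $\alpha=0$, then each ordinary rational point carries one absolutely indecomposable sheaf of class $n\delta$, and $\lambda_i$ carries $p_i$ of them. So $A^\XX_\beta(q)=q+1-t+\sum p_i=q+|I|$, as required. If $\alpha\ne0$, there is one indecomposable sheaf of class $\beta$ when $\alpha$ is a root supported on an arm, and none otherwise. This agrees with Theorem~\ref{thm.mult}(1), applied to $\pm\alpha$.
\end{proof}

\begin{example}
Let the weight sequence be $(2,2,2,2,2)$, and $\alpha=2\alpha_*+\sum_i\alpha_{i1}$. The indecomposable representations of dimension vector $\alpha$ are the $5$-tuples of points of $\PP^1$ taking at least three values, up to $\mathrm{PGL}_2$. Hence
\[ A_\alpha(q)=25+10(q-2)+(q-2)(q-3)=q^2+5q+11. \]
So $\alpha+n\delta$ has multiplicity $11$ in $\fg[z^{\pm1}]$ and $17$ in $\Lg$. It is the latter number which is the constant term of $A^\XX_{\alpha+n\delta}$.
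\end{example}

\section{Recovering the loop algebra from the line bundles}\label{sec.hall}

In this section $\XX$ is defined over $\CC$. Constructible functions on the isomorphism classes of coherent sheaves are multiplied by the rule
\[ (f*g)(M)=\int_{U\subseteq M}f(M/U)\,g(U)\,d\chi, \]
where the integral is taken with respect to the Euler characteristic. This product is associative, and the functions supported on indecomposable objects form a Lie algebra (see \cite{Ri,J}). We only need products of characteristic functions $1_M$ of single sheaves. After a twist, finitely many sheaves and all their extensions are modules over the canonical algebra, so the results for module categories suffice.

Let $\fl$ be the Lie algebra generated by the functions $1_L$, where $L$ runs over the line bundles. Let $\fu\subseteq\fn$ be the sum of the root spaces of $\Lg$ of positive rank.

\begin{theorem}\label{thm.hall}
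Let $\XX$ be wild. Then $\fu\cong\fl$ as $K_0(\coh\XX)$-graded Lie algebras. In particular $\dim\fl_\beta=A^\XX_\beta(0)$ whenever $\rk\beta>0$.
\end{theorem}

\begin{remark}
For the domestic and tubular cases we refer to \cite{S1,LP}.
\end{remark}

The proof has three steps. We construct a surjection $\fu\to\fl$ in Subsection~\ref{sec.surj}. In Subsection~\ref{sec.ideals} we show that a nonzero kernel would contain the coefficients of one particular vector $e^\rho$. In Subsection~\ref{sec.inj} we detect one of these coefficients on a very unstable vector bundle.

\subsection{The surjection}\label{sec.surj}

The following construction is a classical version of the one in \cite{S1}. For $1\le i\le t$, a residue $a$ modulo $p_i$ and $k\in\ZZ$, define an operator on the span of the $1_L$ by
\[ D_{i,a,k}(1_L)=\begin{cases}1_{L(k\vx_i)}&\text{if }a_i(L)=a,\\0&\text{otherwise.}\end{cases} \]

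\begin{lemma}\label{lem.hecke}
For $k\ne0$ the operator $D_{i,a,k}$ extends to a derivation of $\fl$.
\end{lemma}

\begin{proof}
Let $k>0$. The cokernel of $L\to L(k\vx_i)$ is an indecomposable torsion sheaf, whose isomorphism class determines and is determined by $a_i(L)$. Let $S$ be the one belonging to the residue $a$. For any $L$, the commutator $[1_S,1_L]$ is supported on indecomposable sheaves of rank one, that is, on line bundles. Evaluating it there gives $[1_S,1_L]=D_{i,a,k}(1_L)$. So $\ad1_S$ is the desired derivation.

Taking duals is an exact duality on vector bundles, and so induces an anti-automorphism of $\fl$. Conjugation by it turns $D_{i,a,k}$ into $D_{i,-a,-k}$.
\end{proof}

\begin{proposition}\label{prop.surj}
There is a surjective graded homomorphism $\varphi\colon\fu\to\fl$ with the following properties.
\begin{enumerate}
\item Its kernel is stable under $\ad h_{v,r}$ for all $v\in I$ and $r\in\ZZ$.
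\item The functions in $\varphi(\fu\cap\fn^{\ge0})$ vanish on each bundle whose underlying bundle has a summand of negative degree.
\end{enumerate}
\end{proposition}

\begin{proof}
In the Lie algebra $\fl\rtimes\Der\fl$ consider the elements
\[ e_{*,r}=1_{\cO(r\vc)},\qquad e_{ij,r}=D_{i,j-1,rp_i+1}. \]
We check the conditions of Lemma~\ref{lem.simple}. The span of the $1_L$ is $\CC[u^{\pm1}]\otimes\bigotimes_i\CC^{p_i}$, where $u$ is the twist by $\vc$. Here $e_{ij,r}$ acts as $u^r$ times the matrix unit of the $i$-th factor which takes residue $j-1$ to residue $j$. A derivation of $\fl$ is determined by its values on the $1_L$, so the conditions not involving $*$ hold. Further,
\[ [e_{ij,r},e_{*,s}]=\delta_{j1}1_{\cO((r+s)\vc+\vx_i)}. \]
This depends only on $r+s$, and is killed by $e_{ij,0}$. It remains to see that $1_{\cO(r\vc)}$ commutes with $1_{\cO(s\vc)}$ and with $1_{\cO(s\vc+\vx_i)}$. These commutators are supported on indecomposable bundles of class $2\alpha_*+n\delta$ and $2\alpha_*+\alpha_{i1}+n\delta$. There are none, since a bundle of rank two on $\PP^1$ with at most one marked line decomposes.

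By Theorem~\ref{thm.mult}(3) we get a homomorphism $\fn\to\fl\rtimes\Der\fl$. The ideal $\fu$ is generated by the $e_{*,r}$, so it maps into $\fl$. Every $1_L$ arises from some $e_{*,r}$ by applying operators $e_{ij,0}$. So the restriction $\varphi\colon\fu\to\fl$ is surjective.

As a Lie algebra, $\fu$ is generated by its part of rank one. For $x\in\fu_{\alpha+n\delta}$ of rank one, the defining relations of $\Lg$ give $\varphi([h_{v,r},x])=(\alpha_v,\alpha)u^r\varphi(x)$. If $\alpha+n\delta$ is the class of $L$, then $(\alpha_v,\alpha)$ is a sum of terms each depending on only one residue of $L$. For $r\ne0$ this operator is therefore a linear combination of the $D_{i,a,rp_i}$, and extends to a derivation of $\fl$. Then $\varphi$ intertwines $\ad h_{v,r}$ with this derivation on all of $\fu$. This proves (1) for $r\ne0$. For $r=0$ it holds because $\varphi$ is graded.

The $1_L$ with underlying bundle of nonnegative degree generate a subalgebra of $\fl$ which is stable under the $e_{ij,r}$ with $r\ge0$. So this subalgebra contains $\varphi(\fu\cap\fn^{\ge0})$. An iterated extension of line bundles of nonnegative degree on $\PP^1$ has no summand of negative degree, and (2) follows.
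\end{proof}

\subsection{Ideals of $\fu$}\label{sec.ideals}

Let $\XX$ be wild. Then $R$ is nondegenerate, so $\fh$ is spanned by the simple roots. We identify $C$ with its image in $V$, and $\fn$ with $\Lie C\subseteq\Lie V$. For a positive integer $r$ divisible by all $p_i$ we put
\[ \rho_r=r\Big(\alpha_*+\sum_{i,j}(1-j/p_i)\alpha_{ij}\Big). \]
Then
\begin{equation}\label{eq.rho}
 (\rho_r,\alpha_{ij})=0,\qquad(\rho_r,\alpha_*)=-\kappa r,\qquad(\rho_r,\rho_r)=-\kappa r^2.
\end{equation}

\begin{lemma}\label{lem.ideal}
Let $K$ be a nonzero graded ideal of $\fu$ which is stable under all $\ad h_{v,s}$. Then for all sufficiently large $r$ as above, $K$ contains all coefficients $e^{\rho_r}_{[n]}$.
\end{lemma}

\begin{proof}
Let $0\ne x\in K$ have $R$-degree $\alpha$. Let $K'$ be the space of those $\sum_jz^jv_j\in V_\alpha[z^{\pm1}]$ for which the distribution $\sum_jz^jv_j(z)$ has its coefficients in $K$. Choose a vertex $v$ with $(\alpha_v,\alpha)\ne0$. By \eqref{eq.bracket}, the distribution $[x,h_v(z)]$ has this form. It is nonzero since $[x,h_{v,0}]\ne0$. Thus $K'\ne0$.

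Since $K$ is stable under all $\ad h_{v,s}$, formula \eqref{eq.product} shows that $K'$ is stable under the operators $h(k)$ with $h\in\fh$ and $k>0$. By (V1) it contains a nonzero element $f(z)e^\alpha$. As $K$ is graded, we may take $f$ to be a monomial. Hence $K$ contains all coefficients of $e^\alpha$.

We claim that $\gamma=\rho_r-\alpha$ is a root for large $r$. The reflections in the $\alpha_{ij}$ generate a finite group fixing $\rho_r$. Choose $w$ in this group such that $(w\alpha,\alpha_{ij})\ge0$ for all $i,j$. For large $r$, all coefficients of $w\gamma=\rho_r-w\alpha$ are positive, and $(w\gamma,\alpha_v)\le0$ for all $v$ by \eqref{eq.rho}. So $w\gamma$ lies in the fundamental region, and $\gamma$ is a positive imaginary root.

Consequently $C_\gamma\ne0$ by Proposition~\ref{prop.conformal}. This space is stable under the $h(k)$ with $k>0$, so it contains $e^\gamma$. For large $r$ we also have $\rk\gamma>0$, so the coefficients of $e^\gamma$ lie in $\fu$, and
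\[ (\gamma,\alpha)=-\kappa r\rk\alpha-(\alpha,\alpha)<0. \]
By (V2) we get $e^{\rho_r}=\pm e^\gamma_{(k)}e^\alpha$ for some $k\ge0$. Since $K$ is an ideal, the lemma follows from \eqref{eq.product}.
\end{proof}

\subsection{Injectivity}\label{sec.inj}

We keep the notation of the previous subsection, and put $d=\kappa r^2/2$.

\begin{lemma}\label{lem.oper}
There are a bundle $M$ of class $\rho_r+d\delta$ and a function $f\in\fl$ of the same degree, such that $f(M)\ne0$ and the underlying bundle of $M$ has a summand of negative degree.
\end{lemma}

\begin{proof}
Let $L_k=\cO(k\vw+\vc)$ for $1\le k\le r$. The degrees $k\kappa+1$ of these line bundles are strictly increasing, and $\Ext^1(L_k,L_{k+1})\ne0$ by Serre duality. Let $M_1=L_1$, and assume that $M_k\supseteq L_k$ has been constructed. Since $\coh\XX$ is hereditary, there is an extension
\[ 0\to L_{k+1}\to M_{k+1}\to M_k\to0 \]
whose restriction to $L_k$ does not split. Put $M=M_r$. The underlying bundle of its quotient $L_1$ is $\cO_{\PP^1}(-1)$. So the underlying bundle of $M$ has a summand of negative degree.

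The $i$-th residue of $L_k$ is $-k$ modulo $p_i$, so each residue occurs $r/p_i$ times. Hence the $R$-component of the class of $M$ is $\rho_r$, and the coefficient of $\delta$ is
\[ \sum_{k=1}^r(k\kappa+1)-r\sum_i\frac{p_i-1}{2p_i}
 =\frac{\kappa r(r+1)}2+r-\frac{r(\kappa+2)}2=d. \]

We claim that the filtration just constructed is the only filtration of $M_k$ whose factors are $L_1,\dots,L_k$ in some order. Take such a filtration, and consider the first step which contains the given subsheaf $L_k$. Then $L_k$ maps nontrivially to the corresponding factor. For degree reasons this factor is $L_k$, and the map is an isomorphism. So $M_{k-1}=M_k/L_k$ inherits a filtration with the remaining factors, which by induction is the constructed one. If $L_k$ were not the bottom step of our filtration, then the bottom step would map isomorphically onto $L_{k-1}\subseteq M_{k-1}$. This would split the restricted extension. The claim follows.

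Now let $f=[1_{L_1},[1_{L_2},\dots,[1_{L_{r-1}},1_{L_r}]\dots]]$. It is a signed sum of products of the $1_{L_k}$ in pairwise different orders. By the claim, only $1_{L_1}*\dots*1_{L_r}$ contributes to $f(M)$, and $f(M)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.hall}]
Assume that the map $\varphi$ of Proposition~\ref{prop.surj} has a nonzero kernel. By Lemma~\ref{lem.ideal}, we can choose $r$ such that $\varphi$ kills all coefficients of $e^\rho$, where $\rho=\rho_r$.

By \eqref{eq.rho}, the lowest weight occurring in $V_\rho$ is $-d$, and its weight space is $\CC e^\rho$. Consider the basis \eqref{eq.basis} of $\fu_{\rho+d\delta}$, which consists of the elements $b_{[d-1+\wt b]}$. If $\wt b=-d$, such an element is killed by $\varphi$. Otherwise $d-1+\wt b\ge0$, and it lies in $\fn^{\ge0}$. Hence
\[ \fl_{\rho+d\delta}=\varphi\big(\fn^{\ge0}_{\rho+d\delta}\big). \]
By Proposition~\ref{prop.surj}(2), this contradicts Lemma~\ref{lem.oper}. So $\varphi$ is an isomorphism. The last assertion follows from Theorem~\ref{thm.kac}.
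\end{proof}

\section{Conclusions and open questions}\label{sec.questions}

We close by listing some questions on the relation between $\coh\XX$ and $\Lg$, together with the answers we have.

\begin{enumerate}
\item What are the root multiplicities of $\Lg$?
 \begin{enumerate}
 \item For a symmetric Cartan matrix they are the numbers $A_\alpha(1)$, by Theorem~\ref{thm.mult}. They can be computed from Theorem~\ref{thm.hua}.
 \item Hereditary categories with a tilting object over other base fields lead to symmetrizable Cartan matrices. Our proof does not cover these, since it needs the lattice vertex algebra.
 \end{enumerate}
\item What do the coefficients of $A^\XX_\beta$ count?
 \begin{enumerate}
 \item The constant term is the multiplicity of $\beta$ in $\Lg$, by Theorem~\ref{thm.kac}.
 \item For quivers all coefficients are visible in the loop algebra, by Theorem~\ref{thm.mult}(2). We do not know whether the higher coefficients of $A^\XX_\beta$ arise in the same way from a loop algebra in two variables.
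 \end{enumerate}
\item Let $\XX$ be wild. Does the Lie algebra $\fl$ depend on the parameters $\lambda_i$?
 \begin{itemize}
 \item[] No. By Theorem~\ref{thm.hall} it is determined by the weights.
 \end{itemize}
\item What happens for weighted curves of higher genus?
 \begin{itemize}
 \item[] Mellit's formula is available in any genus. One would need an analogue of Theorem~\ref{thm.mult} for stars with loops at the central vertex, which we do not have.
 \end{itemize}
\end{enumerate}

\end{document}
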